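\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HB}{H}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{maintheorem}[equation]{Main Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
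\newtheorem{proposition}[equation]{Proposition}
\newtheorem{assumptions}[equation]{Assumptions}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}

\begin{document}
\title[Birationally commutative surfaces and a Painlev\'e threefold]
{The remaining birationally commutative surfaces, and a Painlev\'e threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a connected graded noetherian domain, generated in degree one, with graded quotient ring $K[z,z^{-1};\sigma]$ for a field $K$. Rogalski and Stafford classified these algebras when $\sigma$ is an automorphism of a projective surface. We treat all the remaining automorphisms in transcendence degree two, and so complete the classification. The new algebras come from linear difference equations of rank two, and we determine exactly which of them are noetherian. It follows that, for surfaces, a balanced dualizing complex forces $A$ to be a twisted homogeneous coordinate ring. We then show that this fails for threefolds. A discrete Painlev\'e equation yields a noetherian domain with a balanced dualizing complex whose noncommutative projective scheme is smooth and satisfies Serre duality, but which is not strongly noetherian and has no point scheme. In particular, a noetherian Artin--Schelter Gorenstein algebra need not be strongly noetherian.
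\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Artin's programme \cite{Ar} asks for a classification of noncommutative projective surfaces, and its first case is that of a commutative function field. Rogalski and Stafford \cite{RS} settled this case, for algebras generated in degree one, under an extra geometric hypothesis. In this paper we remove that hypothesis. We also show that a principal consequence of the classification, that good homological behaviour forces the geometry to be commutative, is false in dimension three.

\subsection{The results}
The base field $k$ is algebraically closed, and \emph{cg} means connected graded. A cg Ore domain $A$ is \emph{birationally commutative} if its graded quotient ring is $Q(A)=K[z,z^{-1};\sigma]$ for a finitely generated field $K$. If $A$ is generated in degree one, we may take $z\in A_1$ and write
\begin{equation}\label{Adef}
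A=\bigoplus_{n\geq0}V_nz^n,\qquad V_n=V\sigma(V)\cdots\sigma^{n-1}(V),
\end{equation}
where $1\in V\subset K$, $\dim_kV<\infty$, and the spaces $\sigma^j(V)$, $j\in\mb Z$, generate $K$. A \emph{model} is an integral projective scheme with function field $K$, and $\sigma$ is \emph{geometric} if it induces an automorphism of some model.

Suppose that $K$ has transcendence degree two. A \emph{ruled model} is a nonsingular model $X$ with a morphism to a nonsingular curve $C$, such that the generic fibre is $\mb P^1$ and $\sigma(k(C))=k(C)$. A point $x\in X$ is a \emph{base point} of a subspace $U\subset K$ if $U\OO_{X,x}$ is not principal. Put
\[
Z=Z(X,V)=\{x\in X: x\text{ is a base point of }\sigma^j(V)\text{ for some }j\in\mb Z\}.
\]
Adapting the terminology of \cite{RS}, we call $V$ \emph{saturating} on $X$ if $Z$ meets every curve in a finite set and misses the fibres over the periodic points of $C$.

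\begin{maintheorem}\label{mainA}
Let $K$ have transcendence degree two, let $\sigma\in\operatorname{Aut}_kK$ be non-geometric, and define $A$ by \eqref{Adef}.
\begin{enumerate}
\item $A$ is noetherian if and only if $V$ is saturating on some ruled model $X\to C$.
\item In that case $C$ is rational or elliptic. The sheaves $\EE_n=\OO_CV_n$ are vector bundles of rank $dn+1$, for some $d\geq1$ and all $n\gg0$, and
$R=\bigoplus\HB^0(C,\EE_n)z^n$ is a noetherian algebra, finite over $A$ on both sides.
\item If $C$ is elliptic, then $A=R$ in large degree. If $C$ is rational, there is an effective divisor $\Delta$, supported at the one or two fixed points of $\sigma$, for which the following holds in large degree. The ideal $I=\bigoplus\HB^0(C,\EE_n(-\Delta))z^n$ lies in $A$, and $A/I\subseteq R/I$ is the inclusion of twisted homogeneous coordinate rings given by a finite equivariant morphism of (possibly nonreduced) projective curves.
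\end{enumerate}
\end{maintheorem}

For geometric $\sigma$, a noetherian $A$ is a twisted homogeneous coordinate ring or a na\"ive blowup algebra in large degree \cite[Theorem~1.1]{RS}. The two theorems together therefore cover every noetherian birationally commutative surface generated in degree one. Recall that $A$ is \emph{strongly noetherian} if $A\otimes_kB$ is noetherian for every commutative noetherian $k$-algebra $B$.

\begin{corollary}\label{corA}
Let $A$ be a birationally commutative noetherian cg domain, generated in degree one, with $\operatorname{tr.deg}K=2$. The following are equivalent: $A$ has a balanced dualizing complex; $A$ is strongly noetherian; $A$ is, in large degree, the twisted homogeneous coordinate ring of a $\sigma$-ample sheaf on a projective surface.
\end{corollary}

Our second theorem shows that this is special to surfaces. Write $\qgr A$ for the category of noetherian graded right $A$-modules modulo those of finite length.

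\begin{maintheorem}\label{mainB}
There is a noetherian cg domain $A$ over $\mb C$, generated in degree one and birationally commutative with $K=\mb C(x_1,x_2,x_3)$, that has the following properties.
\begin{enumerate}
\item $A$ satisfies the condition $\chi$ of \cite{AZ} on both sides and has a balanced dualizing complex.
\item $D^b(\qgr A)\simeq D^b(\coh X)$ for a smooth projective threefold $X$. The category $\qgr A$ has homological dimension three, and an autoequivalence $\omega$ with $\Ext^i(M,N)\cong\Ext^{3-i}(N,\omega M)^*$.
\item $A$ is not strongly noetherian and does not satisfy generic flatness. Its point modules are not parametrized by a scheme of finite type.
\item $\qgr A$ is not equivalent to $\coh T$ for any scheme $T$ of finite type over $\mb C$.
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{corB}
There is a noetherian cg Artin--Schelter Gorenstein $\mb C$-algebra of injective dimension four that is not strongly noetherian.
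\end{corollary}

\subsection{An example}
Let $K=k(x,u)$, let $\tau$ be an automorphism of the $x$-line, and take
\[
\sigma(x)=\tau(x),\qquad\sigma(u)=\frac{a(x)u+b(x)}{c(x)u+e(x)}.
\]
This is the projectivization of a rank two linear difference equation. Suppose that $Z$ misses the periodic fibres. Then, up to a finite set, $Z$ is a finite union of half orbits of $\sigma$. They start at the singularities of the equation and at the base points of $V$. Theorem~\ref{mainA} asks that none of these solutions satisfy an algebraic relation infinitely often.

A non-geometric $\sigma$ that preserves a horizontal curve can never meet this condition (Lemma~\ref{generic}). So no algebra \eqref{Adef} is noetherian when $\sigma$ is non-geometric and $c=0$. On the other hand, the algebras of Rogalski and Sierra \cite{RSi} are noetherian, so the condition does hold for them.

\subsection{History}
Rogalski \cite{Ro2} showed, using work of Diller and Favre \cite{DF}, that the surfaces left open by \cite{RS} have Gelfand--Kirillov dimension four. It was conjectured in \cite[Section~1.5]{RS} that they are never noetherian. Rogalski and Sierra \cite{RSi} disproved this with a family of Koszul algebras, which is the closest precedent for Theorem~\ref{mainA}. Sierra \cite{Si} extended the geometric case to algebras not generated in degree one, and Nevins and Sierra \cite{NS} obtained na\"ive blowups at points as canonical factors in higher dimension.

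The strong noetherian property was introduced in \cite{ASZ} and underlies the Hilbert schemes of \cite{AZ2}. A strongly noetherian birationally commutative domain generated in degree one is a twisted homogeneous coordinate ring in large degree \cite{RZ}. The noetherian but not strongly noetherian algebras of \cite{Ro1,KRS,RS,RSi} all fail $\chi$, so one might have hoped that homological hypotheses would restore the property. Theorem~\ref{mainB} shows that a balanced dualizing complex, smoothness and Serre duality together do not. A different connection between noncommutative geometry and the Painlev\'e equations was found by Okounkov and Rains \cite{OR}.

\subsection{The proofs}
When $\sigma$ is not geometric there is no surface on which to place a bimodule algebra. However, $\sigma$ does act on the curve $C$, and we work there. Section~\ref{sec-ruled} uses the stable point schemes of \cite{RS} to produce a ruled model. Section~\ref{sec-curve} compares $A$ with a bimodule algebra on $C$, in the manner of \cite{AV,VdB1,AS}. Section~\ref{sec-main} decides when that algebra is noetherian, by following a sequence of lattices at each point of $C$.

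On a surface, passing from a model to its translate by $\sigma$ involves elementary transformations. On a threefold it can instead be a flop, which induces a derived equivalence $\Psi$. In Section~\ref{sec-flops} we realize $\qgr A$ as the category of complexes that become sheaves after applying a high power of $\Psi$. This category is noetherian provided that each curve meets only finitely many of the flopping curves. Section~\ref{sec-painleve} verifies this for a translation symmetry of the sixth Painlev\'e equation, using monodromy.

\subsection{Questions}
We have not treated algebras that are not generated in degree one. It would be interesting to have the analogue of \cite{Si} for them. Next, in characteristic zero, can a Zariski dense half orbit of $\sigma$ on a ruled model meet a curve infinitely often? This is a Skolem--Mahler--Lech problem for recurrences with variable coefficients. Finally, we do not know whether the algebra of Corollary~\ref{corB} can be replaced by an Artin--Schelter regular one.

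\section{Ruled models}\label{sec-ruled}

In Sections~\ref{sec-ruled}--\ref{sec-main}, $K$, $\sigma$, $V$ and $A$ are as in the first sentence of Theorem~\ref{mainA}. We let $\sigma$ act on places, valuations and local rings by transport of structure. Passing to $A^{\mathrm{op}}$ replaces $\sigma$ by $\sigma^{-1}$, so each argument has a left-right mirror image. In this section we construct the ruled model and study its generic fibre.

\begin{lemma}\label{stable}
Let $T$ be a projective scheme over a noetherian ring $O$, with morphisms $f_j:T\to\mb P^r_O$ for $j\in\mb Z$. Let $T_N$ be the scheme-theoretic image of $(f_j)_{|j|\leq N}$. Then $T_{N+1}\to T_N$ is an isomorphism for $N\gg0$.
\end{lemma}

\begin{proof}
The closed subschemes $T\times_{T_N}T$ of $T\times_OT$ decrease, so they are constant for $N\geq N_0$, say. For such $N$ the proper map $T_N\to T_{N_0}$ is injective on geometric points, hence finite. The sheaves $\OO_{T_N}$ then form an ascending chain in the direct image of $\OO_T$ on $T_{N_0}$, which is coherent.
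\end{proof}

We call $T_N$, for $N\gg0$, the \emph{stable image}. If every $\sigma^j(V)$ defined a morphism on one model, the stable image would be a model on which $\sigma$, which shifts the indices, is an automorphism. Hence
\begin{equation}\label{nonempty}
Z(X,V)\neq\emptyset\quad\text{for every model }X.
\end{equation}

\begin{lemma}\label{necessary}
If $A$ is noetherian, there is a ruled model on which $Z$ misses all periodic fibres and all periodic horizontal curves.
\end{lemma}

\begin{proof}
By \cite{Ro2}, the degrees of the iterates of a non-geometric $\sigma$ grow linearly when $A$ is noetherian. Such a $\sigma$ preserves a fibration with generic fibre $\mb P^1$; see \cite{DF}, and \cite{BC} for arbitrary characteristic. Let $C$ be its base.

Let $Y$ be the stable scheme of \cite[Section~5]{RS}. It is a model on which $V$ has no base points. We use the following consequence of \cite[Lemma~5.5, Proposition~5.8 and Remark~5.9]{RS}, none of which assumes that $\sigma$ is geometric. If one of the birational maps $\sigma^{\pm1}$ is undefined at a closed point $y\in Y$, then all large powers of the other are defined at $y$, and the resulting points are Zariski dense.

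Choose a nonsingular model $X$ mapping to both $Y$ and $C$. Let $x\in X$ be a closed point on a periodic fibre or on a periodic horizontal curve $\Gamma$. Choose a valuation $\nu$ with residue field $k$ and centre $x$, composite with $\operatorname{ord}_\Gamma$ in the second case. The centres on $X$ of the $\sigma^j\nu$ lie on finitely many curves, so their centres $y_j$ on $Y$ are not dense. Thus $\sigma^{\pm1}$ are defined at every $y_j$, and $\sigma^j(\OO_{Y,y_{-j}})=\OO_{Y,y_0}$ for all $j$. So $\sigma^j(V)\OO_{Y,y_0}$ is principal, and $x\notin Z$.
\end{proof}

Both directions of Theorem~\ref{mainA} may therefore be proved under the following hypotheses. They remain in force until the end of Section~\ref{sec-main}.

\begin{assumptions}\label{ass2}
$X\to C$ is a ruled model. The set $Z$ misses the periodic fibres and meets each periodic horizontal curve in a finite set.
\end{assumptions}

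\begin{notation}
Put $F=k(C)$. The generic fibre is $\mb P=\operatorname{Proj}S$, where $S=\Sym_FM$ and $\dim_FM=2$. We lift $\sigma$ to a semilinear bijection of $M$, and so to an automorphism of $S$. Write $V=g_0^{-1}W$, where $W\subset S_d$ has no common zero on $\mb P$. Replacing $z$ by $g_0^{-1}z$ gives $A=\bigoplus W_nz^n$, where $W_n=W\sigma(W)\cdots\sigma^{n-1}(W)\subset S_{dn}$. We identify $\EE_n$ with $\OO_CW_n$ and put $\EE=\EE_1$. Fix a trivial rank two bundle $\MM\subset M$.
\end{notation}

Since $\sigma\MM\subseteq\MM(D)$ for some divisor $D$, we have $W_n\subseteq\HB^0(C,\Sym^{dn}\MM\otimes\OO(D'))$ with $\deg D'=O(n^2)$. So $A$ has polynomial growth, and is an Ore domain with $Q(A)=K[z,z^{-1};\sigma]$.

\begin{lemma}\label{generic}
\begin{enumerate}
\item $\sigma$ has infinite order on $C$, and no horizontal curve is periodic.
\item $FW_n=S_{dn}$ for $n\gg0$. In particular the ring $FA=\bigoplus FW_nz^n$ is noetherian.
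\item A nonzero homogeneous ideal of $FA$ contains $S_{dn}z^n$ for $n\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion follows from \eqref{nonempty}. For the second, write $\sigma^j(V)\OO_X=\mathfrak b_j\OO_X(D_j)$ with $\mathfrak b_j$ of finite colength. Then $D_j$ is nef, and $D_j\cdot f=d$ for a fibre $f$.

Let $c\in C$ be non-periodic. For $j\gg0$ the lattice $(\sigma^j\MM)_c$ is independent of $j$, and its $d$-th power generates the same fractional ideal as $\sigma^j(W)$ at the points over $c$. The same holds for $j\ll0$. So the $\mathfrak b_j$ have only finitely many different stalks at a given point over $c$.

Suppose that $\Gamma$ is a periodic horizontal curve. Then $D_j\cdot\Gamma$ is the sum of the colength of $\mathfrak b_j$ on the normalization of $\Gamma$ and the degree of the moving part of the restricted linear system. The first term is bounded, by Assumptions~\ref{ass2} and the last paragraph. The second is periodic in $j$. As $\Gamma+mf$ is big for $m\gg0$, the nef divisors $D_j$ have bounded degree. Some $V_N$ defines a birational map, so the degrees of the $\sigma^j$ are bounded. This makes $\sigma$ geometric \cite{DF,BC}, a contradiction.

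(2) For $N\gg0$ the systems $F\sigma^j(W)$, $|j|\leq N$, map $\mb P$ birationally onto its image. Let $\Sigma_N$ be the finite set of points at which this map is not a local isomorphism. Since $\Sigma_{N+1}\subseteq\Sigma_N\cap\sigma\Sigma_N$, the eventual value of $\Sigma_N$ is $\sigma$-stable, and so is empty by (1). Thus some $FW_m$ is very ample.

Extend scalars to $\overline F$ and put $P_n=\overline FS_{dn}/\overline FW_n$. Let $0\neq w\in\overline F\sigma^n(W)$ have divisor $D$. A product of $d$ very ample systems restricts onto $\OO_D$, because $D$ has length $d$. Hence $w:P_n\to P_{n+1}$ is surjective for $n\geq md$. So $\dim P_n$ is eventually constant, and then every nonzero $w$ is bijective. If $P_n\neq0$, then $\det w$ is a form of positive degree on a space of dimension at least two with no nontrivial zero, which is impossible. Therefore $FA$ agrees in large degree with a twist of the noetherian ring $S^{(d)}$.

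(3) By (2), a nonzero homogeneous right ideal equals $gS_{dn-e}z^n$ in large degree, where $g\in S_e$ is the greatest common divisor of its elements. If it is also a left ideal, then $g$ divides $\sigma^r(g)$ for $r\gg0$. The zeros of $g$ are then periodic, so $e=0$.
\end{proof}

By part (1), either $C$ is elliptic and $\sigma$ has no periodic points, or $C=\mb P^1$ and the periodic points are one or two fixed points.

\section{Sheaves on the base curve}\label{sec-curve}

We now compare $A$ with the bimodule algebra $\RR=\bigoplus\EE_nz^n$ and its ring of sections $R$. A graded right $\RR$-module is a sequence of $\OO_C$-modules $\NN_n$ with associative maps $\NN_n\otimes\sigma^n\EE_m\to\NN_{n+m}$. All our modules have coherent components and vanish in low degree. Such a module is \emph{finitely generated} if these maps are onto for $n\gg0$, and $\RR$ is \emph{right noetherian} if its graded right ideals are finitely generated.

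\begin{lemma}\label{vanish}
If $F\otimes\NN$ is finitely generated over $FA$, then $\NN_n$ is globally generated and $\HB^1(C,\NN_n)=0$ for $n\gg0$.
\end{lemma}

\begin{proof}
Let $\mc J_n\subseteq\EE_n$ be the sum of all invertible subsheaves of positive degree. Since $\EE$ is globally generated, $\bigoplus F\mc J_nz^n$ is an ideal of $FA$. It is nonzero, because an element of $F\smallsetminus k$ can be written $b/a$ with $a,b\in W_n$, and then $\OO_Ca+\OO_Cb$ has positive degree. By Lemma~\ref{generic}(3), some $\mc J_r$ has full rank. So $\EE_n$ is generically generated by invertible subsheaves of degree at least $\lfloor n/r\rfloor$.

It follows that $\NN_n$ is generically generated by images of invertible sheaves whose degrees tend to infinity with $n$. On a curve, $\HB^1$ is right exact and kills torsion sheaves. Hence $\HB^1(C,\NN_n(-c))=0$ for $n\gg0$ and all $c\in C$, which gives both assertions.
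\end{proof}

\begin{proposition}\label{finite}
\begin{enumerate}
\item $R$ is a finitely generated $A$-module on both sides.
\item $R$ is right noetherian if and only if $\RR$ is. In that case every graded right ideal $J$ of $R$ equals $\HB^0(C,\OO_CJ)$ in large degree.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The kernels of the surjections $W\otimes_k\sigma\EE_n\to\EE_{n+1}$ form a right module to which Lemma~\ref{vanish} applies. Thus $R_{n+1}=A_1R_n$ for $n\gg0$. The other side is symmetric.

(2) A right ideal $\II$ of $\RR$ is generated in large degree by its sections, so it is finitely generated if $\HB^0(C,\II)$ is. Conversely, suppose that $\RR$ is right noetherian. Then $\OO_CJ$ is generated by finitely many homogeneous elements $a_i\in J$. Apply Lemma~\ref{vanish} to the kernel of $\bigoplus a_i\RR\to\OO_CJ$. It gives $\sum a_iR=\HB^0(C,\OO_CJ)\supseteq J$ in large degree.
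\end{proof}

We turn to the fixed points. We use \cite[Theorem~4.1]{AS} in the following form. Let $T$ be a projective scheme of dimension one with an automorphism $\sigma$, and let $\LL$ be an invertible sheaf for which some $\LL_n=\LL\otimes\sigma\LL\otimes\cdots\otimes\sigma^{n-1}\LL$ is ample. Then $\LL$ is $\sigma^{\pm1}$-ample and $B(T,\LL,\sigma)=\bigoplus\HB^0(T,\LL_n)z^n$ is noetherian \cite{AV}. \emph{A graded subalgebra whose components of large degree generate $\LL_n$ and embed $T$ equals $B(T,\LL,\sigma)$ in large degree.}

Suppose that $C=\mb P^1$, and let $O$ be its semilocal ring at the fixed points. Each $\sigma^j(W)$ defines a morphism from $X\times_C\operatorname{Spec}O$ to a projective space over $O$. Let $\mc Y$ be the stable image. It is flat over $O$, has generic fibre $\mb P$, and carries the automorphism $\sigma$ and the invertible sheaf $\LL=W\OO_{\mc Y}$.

\begin{lemma}\label{fixed}
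Let $\Delta\neq0$ be an effective divisor supported at fixed points, and put $\mc Y_\Delta=\mc Y\times_C\Delta$.
\begin{enumerate}
\item In large degree, $R/\HB^0(C,\RR(-\Delta))=\RR|_\Delta=B(\mc Y_\Delta,\LL,\sigma)$.
\item There is a finite equivariant morphism $\mc Y_\Delta\to T$ such that the image of $A$ in this ring is $B(T,\LL,\sigma)$ in large degree.
\item At a fixed point $c$, every graded right ideal of the ring $\RR_c$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first equality follows from Lemma~\ref{vanish}. For $n\gg0$ the image of $\EE_n|_\Delta$ generates $\LL_n$ and embeds $\mc Y_\Delta$. So $\EE_n|_\Delta\to\HB^0(\mc Y_\Delta,\LL_n)$ is onto for $n\gg0$. By flatness and the vanishing of $\HB^1$, both spaces have dimension $(dn+1)\deg\Delta$.

(2) Let $T$ be the stable image of $\mc Y_\Delta$ under the maps to projective space \emph{over $k$} defined by the $\sigma^j(W)$. Both $\sigma$ and $\LL$ descend to $T$, and $\mc Y_\Delta\to T$ is finite because some $\LL_n$ is ample. Now apply the quoted theorem to $T$.

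(3) A uniformizer $\pi$ at $c$ is normal in $\RR_c$, and $\RR_c/\pi\RR_c$ is noetherian by (1). So the associated graded ring of the $\pi$-adic filtration is noetherian. Each $\EE_{n,c}$ is a finite $\OO_{C,c}$-module. By Krull's intersection theorem, nested graded right ideals with the same associated graded ideal are therefore equal.
\end{proof}

\section{The classification}\label{sec-main}

It remains to understand $\RR$ along the infinite orbits of $C$. We do this first, and then prove Theorem~\ref{mainA} and Corollary~\ref{corA}.

By Proposition~\ref{finite}, $R$ is finite over each of its Veronese subrings, so passing to one does not affect the noetherian property of $R$ or $\RR$. Nor does it change $Z$, since a product of fractional ideals is invertible exactly when each factor is. For the local analysis we may therefore assume that $FW=S_d$.

\begin{notation}\label{lattices}
Outside a finite set $\Sigma\subset C$ we have $X=\mb P(\MM)$, $\sigma\MM=\MM$ and $\EE=\Sym^d\MM$. Choose $\ell\geq1$ and finitely many points $c_i$, in distinct infinite orbits, such that each non-periodic point of $\Sigma$ has the form $\sigma^{-j}c_i$ with $0\leq j<\ell$. For $c=\sigma^sc_i$ put $\Lambda_-=(\sigma^s\MM)_c$ and $\Lambda_+=(\sigma^{s+\ell}\MM)_c$. With products taken in $S$,
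\begin{equation}\label{pastfuture}
(\sigma^j\EE)_c=\Lambda_-^d\quad\text{for }j<s,\qquad(\sigma^j\EE)_c=\Lambda_+^d\quad\text{for }j\geq s+\ell.
\end{equation}
For $n\geq s$ put $J_n=\prod_{s\leq j<n}(\sigma^j\EE)_c$. All these lattices are the images under $\sigma^s$ of the corresponding lattices at $c_i$. If $s\geq0$, then $\Lambda_-=\MM_c$ and $\EE_{n,c}=\Lambda_-^{ds}J_n$ for $n\geq s$. If $s\leq-\ell$, or if $c$ lies on an infinite orbit containing no $c_i$, then $\EE_{n,c}=\MM_c^{dn}$ for all $n$.
\end{notation}

\begin{lemma}\label{saturated}
There is an integer $a_0$ such that, for all $c=\sigma^sc_i$, all $n\geq s$ and all $a\geq a_0$, the lattice $\Lambda_-^aJ_n$ is the full module of sections of the sheaf that it generates on $\mb P(\Lambda_-)$.
\end{lemma}

\begin{proof}
We may take $s=0$. Each $J_n$ has the form $J\Lambda_+^b$, where $J$ is one of $J_0,\dots,J_\ell$. The module $\bigoplus_{a,b}\Lambda_-^aJ\Lambda_+^b$, graded by $a$, is finitely generated over a polynomial ring in two variables over the noetherian ring $\Sym\Lambda_+$. By Serre's theorem it agrees with the sections of its sheaf in all large degrees $a$. This holds for all $b$ at once.
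\end{proof}

\begin{lemma}\label{colon}
Fix $0\neq g\in S_e$, and let $c=\sigma^sc_i$ with $s\gg0$. The equality
\[
gS\cap\Lambda_-^{ds}J_n=g\Lambda_-^{ds-e}J_n
\]
holds for all $n\geq s$ if and only if the horizontal curve $g=0$ contains no point of $Z$ over $c$.
\end{lemma}

\begin{proof}
For $s\gg0$ we have $X=\mb P(\Lambda_-)$ over $c$, and $g$ is a primitive element of $\Lambda_-^e$. Let $\GG$ be the sheaf generated by $J_n$ on $\mb P(\Lambda_-)$, and let $\pi$ be a uniformizer at $c$.

Suppose that $g$ is a unit at each point of $Z$ over $c$, and let $gh\in\Lambda_-^{ds}J_n$ with $h\in S$. Wherever $g$ is a unit, $h$ is a section of $\GG(ds-e)$. At any other point $\GG$ is invertible. As $J_n$ has no common zero on the generic fibre, $\GG$ is there a power of $\pi$ times $\OO(d(n-s))$. Since $g$ is coprime to $\pi$, the element $h$ is again a section of $\GG(ds-e)$. Lemma~\ref{saturated} gives $h\in\Lambda_-^{ds-e}J_n$.

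Conversely, suppose that $g$ vanishes at a point $x\in Z$ over $c$, and take $n=s+\ell+1$. By \eqref{pastfuture}, $\GG$ is not invertible at $x$, so $\GG'=(\GG:\mathfrak m_x)$ is strictly larger than $\GG$. Up to powers of $\sigma$ there are only finitely many such pairs $(\GG,x)$. So $\GG'(ds-e)$ is globally generated for $s\gg0$, and has a section $h$ outside $\GG(ds-e)$. Now $gh$ is a section of $\GG(ds)$, so it lies in $\Lambda_-^{ds}J_n$. The equality therefore fails.
\end{proof}

\begin{proposition}\label{criterion}
$\RR$ is noetherian on both sides if and only if $Z$ meets every curve in a finite set.
\end{proposition}

\begin{proof}
Let $\II\neq0$ be a graded right ideal. Choose $m$ and $g\in S_e$ with $F\II_n=gS_{dn-e}$ for all $n\geq m$. In these degrees
\begin{equation}\label{sandwich}
\II_m\RR\ \subseteq\ \II\ \subseteq\ gS\cap\RR.
\end{equation}
For almost all $c$, the form $g$ is primitive and $\II_{m,c}=g\MM_c^{dm-e}$. For such $c$, Gauss's lemma shows that the outer terms of \eqref{sandwich} agree in every degree, unless $c=\sigma^sc_i$ with $s>-\ell$ and $n>s$. For $s\gg0$, their stalks in the remaining degrees are the two sides of the equality in Lemma~\ref{colon}.

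If $Z$ meets every curve in a finite set, it follows that $\II_{\geq m}=\II_m\RR$ away from finitely many points $c$. At a fixed point, $\II_c$ is finitely generated by Lemma~\ref{fixed}(3). At a non-periodic point, \eqref{pastfuture} shows that a tail of $\II_c$ is a submodule of a finitely generated module over a commutative noetherian ring $\bigoplus\Lambda^{dn}$. Hence $\II$ is finitely generated. Left ideals are treated symmetrically.

Conversely, suppose that an irreducible curve contains infinitely many points of $Z$. By \eqref{pastfuture}, $Z$ is finite in each fibre, so the curve is horizontal, say $g=0$. The points lie over $\sigma^sc_i$ with $|s|$ unbounded, and by symmetry we may assume that $s\to+\infty$. For $\II=gS\cap\RR$ and every $m$, Lemma~\ref{colon} gives $\II_m\RR\neq\II_{\geq m}$. So $\RR$ is not right noetherian.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{mainA}.}
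Suppose that $A$ is noetherian, and take the model given by Lemma~\ref{necessary}. By Proposition~\ref{finite}, $R$ and $\RR$ are noetherian. So $V$ is saturating by Proposition~\ref{criterion}.

Now suppose that $V$ is saturating. The same two propositions and Lemma~\ref{generic} prove (2). For (3) we use the conductor argument of \cite{AS,RS}. Since $R\subset Q(A)$ is finite over $A$ on both sides, the product
\[
J=\{a\in A:Ra\subseteq A\}\cdot\{a\in A:aR\subseteq A\}
\]
is a nonzero ideal of $R$ contained in $A$. By Lemma~\ref{generic}(3), some $\EE_m/\OO_CJ_m$ is a torsion sheaf, killed by $\OO_C(-D)$ say. As $J$ is two-sided, $\EE_n/\OO_CJ_n$ is killed by both $\OO_C(-D)$ and $\OO_C(-\sigma^{n-m}D)$. For $n\gg0$ it is therefore killed by $\OO_C(-\Delta)$, where $\Delta$ is the part of $D$ supported at fixed points. By Proposition~\ref{finite}(2), $I_{\geq n_0}\subseteq J\subseteq A$ for some $n_0$. If $C$ is elliptic then $\Delta=0$. Otherwise we may assume $\Delta\neq0$ and apply Lemma~\ref{fixed}. This proves (3).

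Finally, put $I'=I_{\geq n_0}$. By (3), $A/I'$ is noetherian. If $H$ is a right ideal of $A$, then $HI'$ is a right ideal of $R$, so it is finitely generated over $A$. Also $H/HI'$ is a submodule of the finitely generated $A/I'$-module $HR/HI'$. Thus $A$ is right noetherian, and by symmetry it is noetherian.\qed

\medskip
\noindent{\bf Proof of Corollary~\ref{corA}.}
For geometric $\sigma$ this is \cite[Corollary~1.2]{RS}. For non-geometric $\sigma$ the third condition fails, and so does the second, by \cite[Theorem~1.2]{RZ}. If $A$ had a balanced dualizing complex it would satisfy $\chi$ \cite[Theorem~6.3]{VdB2}. Then so would $R$, and $\Ext^1_{\qgr R}(R,R)$ would be finite dimensional \cite[Theorems~8.3 and~7.4]{AZ}. We show that it is not. By Lemma~\ref{vanish} and Proposition~\ref{finite} we may compute with tails of $\RR$-modules. As $\RR$ is generated in degree one, we may also assume that $FW=S_d$.

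At $c=\sigma^sc_i$ with $s\geq1$, there is a rank one torsion-free sheaf $\GG_c$ on $\mb P(\Lambda_+)$ such that $\EE_{n,c}=\HB^0(\GG_c(dn))$ for $n\gg0$. If $\GG_c$ is invertible, then $\mb P(\Lambda_-)=\mb P(\Lambda_+)$ and no $\sigma^j(W)$ has a base point on this scheme. The same then holds throughout the orbit of $c$. Were this so for every $i$, finitely many blowups of $X$ would contradict \eqref{nonempty}. Hence $\GG_c$ is non-invertible for infinitely many $c$.

Take any $r$ of these points. At each, choose $\GG_c\subset\GG'_c\subseteq\GG_c^{**}$ with $\GG'_c/\GG_c=k(x_c)$. Replacing $\GG_c$ by $\GG'_c$ gives an exact sequence of tails
\[
0\to\RR\to\NN\to\textstyle\bigoplus_cP_c\to0.
\]
A surjection $\GG_c\to k(x_c)$ gives a nonzero morphism $\RR\to P_c$. On the other hand, a morphism $\RR\to\NN$ is multiplication by some $h\in F$, as one sees on the generic fibre. Since $\GG'_c\subseteq\GG_c^{**}$, the function $h$ has no poles, and so is constant. Therefore $\dim\Ext^1(\RR,\RR)\geq r-1$ for every $r$.\qed

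\section{Infinite sequences of flops}\label{sec-flops}

From now on $k=\mb C$. In this section we construct an algebra from a birational self-map of a threefold, under three geometric hypotheses, and deduce Theorem~\ref{mainB}. The hypotheses are realized in Section~\ref{sec-painleve}. A \emph{standard flop} blows up disjoint smooth rational curves with normal bundle $\OO(-1)^2$, and contracts each exceptional divisor $\mb P^1\times\mb P^1$ along its other ruling.

\begin{assumptions}\label{ass5}
$X$ is a smooth projective rational threefold with a morphism to $\mb P^1$, and $\sigma$ is a birational self-map of $X$ covering $\tau:\lambda\mapsto\lambda+1$. Moreover:
\begin{enumerate}
\item $\sigma=qp^{-1}$, where $X\xleftarrow{p}Y\xrightarrow{q}X$ is a standard flop. There is one flopping curve over each point of a nonempty finite set $\Sigma\subset\mb A^1$, and the points of $\Sigma$ lie in distinct $\tau$-orbits.
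\item $\sigma^*$ is unipotent on $N^1(X)$.
\item Every curve in $X$ meets only finitely many of the curves flopped by the maps $\sigma^n$, $n\in\mb Z$.
\end{enumerate}
\end{assumptions}

These conditions are symmetric in $\sigma$ and $\sigma^{-1}$. Applying (3) to a hyperplane section shows that a surface contains only finitely many of the flopped curves.

\begin{notation}
Call $c\in\mb P^1$ \emph{special of age $j\geq0$} if $\tau^jc\in\Sigma$. Then $\sigma^j$ is an isomorphism near the fibre over $c$, and we let $C_c$ be the preimage there of the flopping curve. Let $q_0:Y_n\to X$ blow up the $C_c$ of age less than $n$, with exceptional divisors $E_c$. The maps $q_i=\sigma^iq_0$ are morphisms for $0\leq i\leq n$. For a very ample divisor $L$, put $\LL=\OO_X(L)$, $L_n=\sum_{i<n}q_i^*L$ and $\LL_n=\OO_{Y_n}(L_n)$. Write $f$ for the class of a fibre.
\end{notation}

As in \cite{Ke}, unipotence is the source of positivity.

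\begin{lemma}\label{unipotent}
For each $r\geq1$ there are an integer $m$ and rational numbers $a_i$ with $|a_i|\leq\frac14$ such that $rL\equiv\sum_{0\leq i<m}a_i\sigma^{*i}L$. They do not depend on $L$.
\end{lemma}

\begin{proof}
Suppose that $(1-\sigma^*)^\nu=0$. Then $(1-\sigma^{*s})^\nu=0$ for all $s\geq1$. This expresses $L$ in terms of $\sigma^{*s}L,\dots,\sigma^{*\nu s}L$, with coefficients at most $2^\nu$ in absolute value. Now average over sufficiently many powers $s$ of $\nu+1$.
\end{proof}

In particular,
\begin{equation}\label{degree}
\textstyle\sum_{i=0}^jL\cdot\sigma^iC_c\ \geq\ rL\cdot C_c\qquad\text{if $c$ has age $j\geq m$.}
\end{equation}
Let $E$ be the exceptional divisor of $p$. We replace $L$ by a multiple so that the following hold, for both $\sigma$ and $\sigma^{-1}$. The divisors $\frac18L-K_X$, $\frac14L-f$ and $\frac18p^*L-E$ are nef, and $\HB^0(X,\LL)\to\HB^0(C_c,\LL)$ is onto for the finitely many $c$ at which \eqref{degree} fails for $r=2$. Since $K_{Y_n}=q_0^*K_X+\sum E_c$, it follows that
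\begin{equation}\label{nef}
\textstyle\frac18L_n-\sum E_c,\qquad\frac14L_n-K_{Y_n},\qquad\frac14L_n-nf\qquad\text{are nef for }n\geq1.
\end{equation}

By the theorem of Bondal and Orlov on standard flops \cite{BO}, the functor
\[
\Psi=Rq_*Lp^*(-\otimes\LL)
\]
is an autoequivalence of $D=D^b(\coh X)$. Over a given point of $\mb P^1$ at most one step of $\Psi^n$ involves a flop, so $\Psi^n=Rq_{n*}(Lq_0^*(-)\otimes\LL_n)$. If $c$ is not special, or has age at least $n$, then over $c$ the functor $\Psi^n$ is just a twist followed by an isomorphism. Define
\[
\CC=\{\FF\in D:\Psi^n\FF\in\coh X\text{ for all }n\gg0\}.
\]

\begin{lemma}\label{transverse}
Let $\FF\in\coh X$. For all but finitely many $c\in\mb P^1$, and for all $n\geq0$, the complex $\Psi^n\FF$ is a sheaf flat over $\mb P^1$ along the fibre over $\tau^nc$.
\end{lemma}

\begin{proof}
Discard the finitely many $c$ over which $\FF$ is not flat. We need only consider special $c$, of age $j<n$. The locus where $\FF$ is not locally free has dimension at most two, and the locus where it has projective dimension greater than one has dimension at most one. By Assumptions~\ref{ass5}(3), almost every $C_c$ is not contained in the first locus and is disjoint from the second.

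Near such a curve, $\FF$ is the cokernel of an injection of vector bundles. This stays injective on $Y_n$, so $Lq_0^*\FF=q_0^*\FF$ has projective dimension at most one near $E_c$. Its associated points there have codimension at most one, and it is locally free at the generic point of $E_c$. So no associated point lies over $c$. Thus $q_0^*\FF\otimes\LL_n$ is flat over $c$, and so is its direct image.

Finally, $\FF$ is a quotient of a sum of copies of some $\LL^{-r}$. By \eqref{degree}, for almost all $c$ the sheaf $q_0^*\LL^{-r}\otimes\LL_n$ has nonnegative degree on the curves in $E_c$ contracted by $q_n$. Its higher direct images therefore vanish. The functor $R^1q_{n*}$ is right exact, since the fibres have dimension at most one, so it also kills $q_0^*\FF\otimes\LL_n$.
\end{proof}

\begin{proposition}\label{heart}
$\CC$ is the heart of a bounded t-structure on $D$, and every object of $\CC$ is noetherian.
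\end{proposition}

\begin{proof}
Let $\FF\in D$. Choose $m$ greater than the ages of all special points excluded by Lemma~\ref{transverse} for the cohomology sheaves of $\FF$. We claim that each $\mc H=\mc H^i(\Psi^m\FF)$ remains a sheaf under every $\Psi^n$, $n\geq0$. This is clear over a non-special point. If $\tau^mc$ is special, then $c$ has age at least $m$, so $\mc H=\Psi^m\mc H^i(\FF)$ over $\tau^mc$, and the lemma applies.

Thus the truncation triangles of $\Psi^m\FF$ remain truncation triangles under all $\Psi^n$. It follows that the objects which eventually lie in $D^{\leq0}$, respectively $D^{\geq0}$, form a bounded t-structure. Its heart is $\CC$, and a sequence in $\CC$ is exact if and only if it eventually becomes an exact sequence of sheaves.

Given $c\in\mb P^1$, fix $n$ with $\tau^nc$ non-special, and let $\FF_c$ be the restriction of $\Psi^n\FF$ to $X\times_{\mb P^1}\operatorname{Spec}\OO_{\tau^nc}$. Then $\FF\mapsto\FF_c$ is an exact functor from $\CC$ to coherent sheaves, as is restriction to the generic fibre. Since $\Psi$ is an equivalence that is semilinear over $\mb P^1$, an object with every $\FF_c=0$ is zero. Call an object of $\CC$ \emph{vertical} if it vanishes on the generic fibre.

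Let $\FF^1\subseteq\FF^2\subseteq\cdots$ be subobjects of $\FF\in\CC$. The chain stabilizes on the generic fibre. After factoring out one term and applying a power of $\Psi$, we may assume that each $\FF^i$ is vertical and that $\FF$ is a sheaf. By Lemma~\ref{transverse}, almost every $\FF_c$ is flat, and then $\FF^i_c=0$ for all $i$. At each of the finitely many other points the chain $\FF^i_c$ stabilizes.
\end{proof}

\begin{proposition}\label{serre}
If $\FF\in\CC$, then $\HB^i(X,\Psi^n\FF)=0$ for all $i>0$ and $n\gg0$.
\end{proposition}

\begin{proof}
First let $\FF$ be vertical. We may assume that it is a sheaf supported on finitely many non-special fibres, so that $\HB^i(\Psi^n\FF)=\HB^i(\FF\otimes\LL_n)$. By Lemma~\ref{unipotent}, for any $r$ the divisor $L_n-rL$ is nef on these fibres when $n\gg0$. Fujita's theorem \cite[Theorem~1.4.35]{La} now applies.

Next fix $r\geq1$, and take $m$ and $a_i$ from Lemma~\ref{unipotent}. On $Y_m$ we have $rq_0^*L-\sum a_iq_i^*L\equiv G$, where $G$ is a $\mb Q$-combination of the disjoint smooth divisors $E_c$. For $s\geq0$ put
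\[
\mc P_s=\Psi^{-m}Rq_{m*}\OO_{Y_m}\bigl(L_m-rq_0^*L+\lceil G\rceil-sf\bigr).
\]
For $n\geq m$, we have $\Psi^n\mc P_s=Rq_{n*}\OO_{Y_n}(K_{Y_n}+\lceil N\rceil)$, where $N=L_n-rq_0^*L+G-sf-K_{Y_n}$. Setting $a_i=0$ for $i\geq m$, we find
\[
N\equiv\textstyle(\frac14L_n-K_{Y_n})+(\frac14L_n-sf)+\sum_{i<n}(\frac12-a_i)q_i^*L.
\]
By \eqref{nef}, this is nef and big for $n\geq\max(m,s)$. The Kawamata--Viehweg theorem, in its relative and absolute forms \cite[Section~9.1]{La}, shows that $\mc P_s$ lies in $\CC$ and satisfies the proposition.

Now let $\FF\in\CC$ be arbitrary. On the generic fibre, $\FF$ is a quotient of a sum of copies of some $\LL^{-r}$, and $\mc P_s\cong\LL^{-r}$. Clearing denominators gives a morphism $\mc P_s^{\oplus e}\to\FF$ with vertical cokernel, for some $s$ and $e$. The result holds for $i>3$, and follows for all $i>0$ by descending induction, applied to the kernel of this morphism.
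\end{proof}

\begin{proposition}\label{ample}
\begin{enumerate}
\item Let $\mb S$ be an infinite set of positive integers. Every $\FF\in\CC$ is a quotient of a finite sum of objects $\Psi^{-n}\OO_X$ with $n\in\mb S$.
\item $\Ext^i_\CC(\FF,\GG)=\Hom_D(\FF,\GG[i])$ for $\FF,\GG\in\CC$, and $D^b(\CC)\simeq D$.
\item Put $B_n=\Hom(\OO_X,\Psi^n\OO_X)=\HB^0(Y_n,\LL_n)$. Then $B_1B_n=B_{n+1}$ for $n\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c$ have age $j<n$. Near the curve $q_n(E_c)$, the complex $\Psi^n\OO_X$ is, up to an invertible sheaf, the power of the ideal of that curve with exponent $\sum_{i\leq j}L\cdot\sigma^iC_c$. In particular $\OO_X\in\CC$.

(1) The skyscraper sheaf $\OO_x$ at a point of a non-special fibre is a simple object of $\CC$. If $0\neq\GG\in\CC$, then some $\GG_c$ is nonzero, so some $\Psi^m\GG$ maps onto such an $\OO_x$. By Proposition~\ref{serre}, $\HB^0(\Psi^n\GG)\neq0$ for $n\gg0$.

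Let $\FF'\subseteq\FF$ be the sum of the images of all maps $\Psi^{-n}\OO_X\to\FF$ with $n\in\mb S$. It is a finite sum, by Proposition~\ref{heart}. Proposition~\ref{serre} gives $\HB^0(\Psi^n(\FF/\FF'))=0$ for large $n\in\mb S$. Hence $\FF'=\FF$.

(2) By (1) and Proposition~\ref{serre}, the $\delta$-functor $\Hom_D(-,\GG[i])$ on $\CC$ is effaceable. This proves the first assertion, and the second follows from \cite[Lemma~1.4]{Be}.

(3) By Proposition~\ref{serre}, it suffices to show that $B_1\otimes\OO_X\to\Psi\OO_X$ is an epimorphism in $\CC$. After applying $\Psi^n$, it is surjective away from the curves $q_{n+1}(E_c)$. On the fibre at a point of such a curve it is the multiplication map
\[
\HB^0(X,\LL)\otimes\HB^0(C_c,\OO(b))\to\HB^0(C_c,\OO(a+b)),
\]
where $a=L\cdot C_c$, $b=\sum_{1\leq i\leq j}L\cdot\sigma^iC_c$ and $j$ is the age of $c$. If $b\geq a$, this is onto by the base-point-free pencil trick. Otherwise it is onto by the choice of $L$.
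\end{proof}

\noindent{\bf Proof of Theorem~\ref{mainB}.}
Take $(X,\sigma)$ from Theorem~\ref{painleve} below. The algebra $B=\bigoplus_{n\geq0}B_n$ is a subring of $\mb C(X)[z;\sigma^*]$, and $B_1$ is very ample. By Proposition~\ref{ample}(3), some Veronese ring $A=B^{(e)}$ is generated in degree one.

(1) Propositions~\ref{heart}, \ref{serre} and~\ref{ample}(1) say that $\Psi^e$ is an ample autoequivalence of $(\CC,\OO_X)$ in the sense of Artin and Zhang. By \cite[Theorem~4.5]{AZ}, $A$ is right noetherian, satisfies $\chi_1$, and has $\qgr A\simeq\CC$. By Proposition~\ref{ample}(2), cohomology in $\qgr A$ is finite dimensional, and it vanishes above degree three, since any two objects become sheaves under a power of $\Psi$. Serre vanishing holds by Proposition~\ref{serre}. Hence $A$ satisfies $\chi$ \cite[Theorem~7.4]{AZ}. The same applies on the left, because $B^{\mathrm{op}}$ is the algebra attached to $\sigma^{-1}$. Thus $A$ has the balanced dualizing complex $R\Gamma_{\mathfrak m}(A)^*$, by \cite[Theorem~6.3]{VdB2}.

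(2) Since $p^*K_X=q^*K_X$, tensoring with $\omega_X$ commutes with $\Psi$ and preserves $\CC$. Now use Proposition~\ref{ample}(2) and Serre duality on $X$.

(3) We adapt arguments from \cite{KRS}. Let $c$ have age $j$, and let $x\in C_c$. The globally generated sheaf $\LL_n$ is trivial on the curve $q_0^{-1}(x)$ for $n=j+1$, but has positive degree on it for $n>j+1$. So $x$ is a base point of $B_n$ for $n>j+1$. For an affine open set $U\subset X$, the cyclic $\OO(U)\otimes A$-module $\OO(U)A$ is therefore not flat at any point of $U\cap\bigcup C_c$. This set is dense, so generic flatness fails. By \cite[Theorem~0.1]{ASZ}, $A$ is not strongly noetherian.

Evaluation at two distinct points of $q_0^{-1}(x)$ gives non-isomorphic point modules which agree in degrees up to $j/e$, and $j$ is arbitrary. If a scheme $T$ of finite type parametrized the point modules, the closed subsets of $T\times T$ on which the truncations agree would stabilize. This is a contradiction.

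(4) Let $x\in q(E)$. The objects $\Psi^{-n}\OO_x$ are simple. By the first paragraph of the proof of Proposition~\ref{ample}, $\Hom(\OO_X,\Psi^{-n}\OO_x)=\Hom(\Psi^n\OO_X,\OO_x)$ has dimension greater than $n$. But a coherent sheaf on a scheme of finite type has fibres of bounded dimension.\qed

\medskip
\noindent{\bf Proof of Corollary~\ref{corB}.}
For $n\geq0$ and $i>0$, we have $\HB^i(\Psi^n\OO_X)=0$, by \eqref{nef}, Kawamata--Viehweg vanishing and the rationality of $X$. For $n>0$ the space $\HB^i(\Psi^{-n}\OO_X)$ is dual to $\HB^{3-i}(Y_n,K_{Y_n}+L_n-\sum E_c)$, which vanishes for $i<3$. So the balanced dualizing complex of $A$ is $\Omega[4]$, for a bimodule $\Omega$ concentrated in positive degrees and finite on both sides.

As in commutative algebra, we form the trivial extension $A'=A\oplus\Omega$ with $\Omega^2=0$. It is noetherian and cg. On either side, $\RHom_A(A',\Omega)\cong\Omega\oplus A$ is the free $A'$-module generated by the projection $A'\to\Omega$. Hence $\RHom_{A'}(-,A')\cong\RHom_A(-,\Omega)$, and $A'$ is Artin--Schelter Gorenstein of injective dimension four. It is not strongly noetherian, because its factor ring $A$ is not.\qed

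\section{The Painlev\'e threefold}\label{sec-painleve}

We now construct a pair $(X,\sigma)$ satisfying Assumptions~\ref{ass5}. The first two conditions follow from the known geometry of the sixth Painlev\'e equation, which we recall. The real work lies in the third.

Let $\mathfrak h=\mb C^5$ have coordinates $\alpha_0,\dots,\alpha_4$. We regard them as the simple roots of type $D_4^{(1)}$, with null root $\delta=\alpha_0+\alpha_1+2\alpha_2+\alpha_3+\alpha_4$ and Weyl group $\mathsf W=\langle s_0,\dots,s_4\rangle$. Fix $t\in\mb C\smallsetminus\{0,1\}$. Let $\mc S\to\mathfrak h$ be obtained from $\mb P^1_\xi\times\mb P^1_\eta\times\mathfrak h$ by blowing up, in order, the sections
\[
(0,0),\quad(0,\alpha_4),\quad(\infty,-\alpha_2),\quad(\infty,-\alpha_1-\alpha_2),\quad(1,\infty),\quad(t,\infty),
\]
and then the sections $(\xi-1)\eta=\alpha_3$ and $(\xi-t)\eta=t\alpha_0$ infinitely near to the last two. Let $\mc D$ be the polar divisor of $d\eta\wedge d\xi/\xi$. The action of $\mathsf W$ on $\mathfrak h$ lifts to a birational action on $\mc S$, in which $s_1$ fixes $(\xi,\eta)$ and
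\[
s_0:\eta\mapsto\eta-\frac{\alpha_0\xi}{\xi-t},\quad
s_2:(\xi,\eta)\mapsto\Bigl(\frac{\xi(\eta+\alpha_2)}{\eta},\eta+\alpha_2\Bigr),\quad
s_3:\eta\mapsto\eta-\frac{\alpha_3\xi}{\xi-1},\quad
s_4:\eta\mapsto\eta-\alpha_4.
\]
This action preserves the two-form and commutes with simultaneous scaling of $\eta$ and the $\alpha_i$. We use the following facts.

\begin{enumerate}
\item[(P1)] The map $s_i$ is an isomorphism over $\alpha_i\neq0$. Over a line crossing $\alpha_i=0$ transversally, it is the standard flop of a curve disjoint from $\mc D$. The $s_i$ act on the Picard group of a fibre as the reflections in classes spanning a root lattice of type $D_4^{(1)}$. See \cite{Sa,SU,KNY}.
\item[(P2)] For $(\alpha,t)$ in a dense open subset of $\{\delta=1\}\times\mb A^1$, the family $\mc S\smallsetminus\mc D$ is the moduli space of stable parabolic rank two connections with logarithmic poles at $0,1,t,\infty$. Up to sign and integers, the exponent differences are $\alpha_4,\alpha_3,\alpha_0,\alpha_1$. If none of these is an integer, the connections on a complete curve in a fibre are reducible. See \cite{IIS1,IIS2}.
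\item[(P3)] For standard monodromy matrices $M_0,M_t,M_1\in\mathrm{SL}_2$, the traces $x_1=\tr M_0M_t$, $x_2=\tr M_tM_1$ and $x_3=\tr M_0M_1$ satisfy
\[
\Phi=x_1x_2x_3+x_1^2+x_2^2+x_3^2-\theta_1x_1-\theta_2x_2-\theta_3x_3+\theta_4=0,
\]
where the $\theta_i$ depend only on $\alpha$. This surface is smooth if no real root vanishes at $\alpha$. When $t$ circles $0$, the traces are transformed by the product of the involutions $x_i\mapsto x_i-\partial\Phi/\partial x_i$ for $i=2,3$. When $t$ circles $1$, the same holds with $i=1,3$. See \cite{Iw,CL}.
\end{enumerate}

Fact (P1) is often stated with $\delta=1$, but it does not depend on this normalization. After elementary transformations at $(1,\infty)$ and $(t,\infty)$, each $s_i$ with $i\neq2$ reverses the order of blowing up two sections which meet transversally over $\alpha_i=0$. The map $s_2$ exchanges the two small resolutions of the conic bundle $\xi'\xi''=\eta(\eta+\alpha_2)$.

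Choose a translation $T\in\mathsf W$, say $T(b)=b+\delta(b)v$, such that no real root vanishes at $v$. Here $\delta(v)=0$ and the $\alpha_i(v)$ are integers. Choose $(a,t)$ very general with $\delta(a)=1$. In particular, the $\alpha_i(a)$ are linearly independent over $\mb Q$, and $t$ is transcendental over the field they generate. If a real root $\beta$ and a rational linear form $\gamma$ both vanish at $a+\lambda v$, then $\beta(v)\gamma-\gamma(v)\beta$ vanishes at $a$, and so is zero. Thus
\begin{equation}\label{onewall}
\beta(a+\lambda v)=\gamma(a+\lambda v)=0\quad\Longrightarrow\quad\gamma\in\mb Q\beta.
\end{equation}

Restrict $\mc S$ to $(\mb Ca+\mb Cv)\smallsetminus\{0\}$ and divide by scaling. This gives a threefold $X\to\mb P^1$ whose fibre over $\lambda\in\mb A^1$ is $\mc S_{a+\lambda v}$. It is obtained from $\mb P^1\times\mb F_1$ by blowing up eight sections, so it is smooth, projective and rational. The translation $T$ induces a birational map $\sigma$ covering $\lambda\mapsto\lambda+1$.

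\begin{theorem}\label{painleve}
The pair $(X,\sigma)$ satisfies Assumptions~\ref{ass5}.
\end{theorem}

\begin{proof}
Write $T$ as a reduced word. By (P1), its steps fail to be isomorphisms exactly where one of the inversions of $T$ vanishes. The inversions are the positive roots $\beta$ for which $T\beta=\beta-\beta(v)\delta$ is negative, and each occurs at one step. None vanishes at $\lambda=\infty$, and by \eqref{onewall} they vanish at distinct points of $\mb A^1$. So $\sigma$ is a standard flop over the set $\Sigma$ of these points. Suppose that the inversion $\beta$ vanishes at $\lambda$, and let $j>0$. The only positive real root vanishing at $\lambda+j$ is $-T^j\beta$, which is not an inversion. This proves (1).

A translation acts unipotently on the root lattice, and trivially on the quotient of the Picard group by that lattice. The kernel of restriction from $N^1(X)$ to the generic fibre is spanned by the invariant class $f$. This proves (2).

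The curves flopped by powers of $\sigma$ are disjoint from $\mc D$, and they lie in distinct fibres, over zeros of real roots. So (3) follows from the next proposition.
\end{proof}

\begin{proposition}\label{DML}
Let $\Gamma\subset X$ be an irreducible curve. There are only finitely many zeros $\lambda$ of real roots for which $\Gamma$ meets a complete curve in $X_\lambda\smallsetminus\mc D$.
\end{proposition}

The idea is that $\Gamma$ depends algebraically on $t$. If the proposition failed, this dependence would be isomonodromic, and that is impossible for general exponents. We read off the monodromy by letting two poles collide, as in Jimbo's work \cite{Ji}.

\begin{proof}
\textbf{Step 1.} Suppose not. Then $\Gamma$ dominates $\mb P^1$ and is not contained in $\mc D$. There are finitely many real roots modulo $\delta$, and all are conjugate under $\mathsf W$. Each $w\in\mathsf W$ is an isomorphism over all but finitely many points of our line. Replacing $(a,v,\Gamma)$ by $(wa,wv,w\Gamma)$, we may assume that $\alpha_2\in\mb Z$ at infinitely many of the points in question. By \eqref{onewall}, the numbers $\alpha_0,\alpha_1,\alpha_3,\alpha_4$, $\alpha_0\pm\alpha_4$ and $\alpha_0\pm\alpha_3$ are irrational at these points. By (P2), almost all the corresponding connections are reducible.

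A finite cover of $\Gamma$ carries, generically, a family of connections. A cyclic vector turns it into a Fuchsian equation $y''=Q(x)y$ with the same projective monodromy. A reducible member of the family has a solution with
\begin{equation}\label{riccati}
y'/y=\textstyle\sum_ir_i/(x-\xi_i).
\end{equation}
The $r_i$ are local exponents. Modulo $\frac12\mb Z$, they equal $\pm\alpha_4/2$, $\pm\alpha_3/2$ and $\pm\alpha_0/2$ at $0$, $1$ and $t$, and they vanish elsewhere.

All these data are defined over $\overline{k_0(t)}$, for some countable algebraically closed field $k_0\subset\mb C$ which contains the $\alpha_i(a)$ but not $t$. We now treat $t$ as an indeterminate and extend scalars from $k_0$ to $\mb C$. This gives a smooth projective surface $H$, with a generically finite morphism $(\lambda,t):H\to\mb P^1\times\mb P^1$, and a family of connections over an open subset, with $Q\in\mb C(H)(x)$. By a \emph{fibre} we shall mean a fibre of the Stein factorization of $\lambda$. Infinitely many fibres are irreducible curves along which \eqref{riccati} holds, with $r_i$ constant and $\xi_i$ algebraic in $t$. Call them \emph{Riccati fibres}.

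\medskip\noindent\textbf{Step 2.} Let $H_0$ be a component of $t=0$ that dominates the $\lambda$-line. It meets every fibre. After a ramified cover, we have local coordinates $(\lambda,s)$ with $t=s^e$ at all but finitely many points of $H_0$. Put $P=x^2Q+\frac14$. For any solution $y$, the function $u=xy'/y-\frac12$ satisfies
\begin{equation}\label{riccati2}
x\,\partial_xu+u^2=P.
\end{equation}
Substitute $x=s^rw$, where $0<r<e$. After enlarging $e$, we can choose $r$ so that the numerator and denominator of $P$ each have a single dominant monomial in $w$ as $s\to0$. Then
\[
P=s^bw^{b'}(P_0+P_1s+P_2s^2+\cdots).
\]
Here $P_0\neq0$ is an algebraic function on $H_0$, and the $P_m$ are Laurent polynomials in $w$ with coefficients in the function field of a fixed finite cover of $H_0$. Near all but finitely many points of $H_0$, the series converges for $\frac12<|w|<2$ and small $s$.

On a Riccati fibre, let $u$ come from \eqref{riccati}. As $s\to0$, each term $r_ix/(x-\xi_i)$ tends to $r_i$, to $0$, or to $r_iw/(w-w_i)$ for some $w_i\neq0$. The first case occurs for $\xi_i=0,t$, and the second for $\xi_i=1$. So $u$ tends to a rational function $\bar u(w)$ with
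\[
\bar u(0)\in\tfrac12(\pm\alpha_0\pm\alpha_4)+\tfrac12\mb Z,
\]
which is irrational. By \eqref{riccati2}, $P$ tends to $w\bar u'+\bar u^2$, whose value at $w=0$ is $\bar u(0)^2\neq0$. Therefore $b=b'=0$, and $\mu_0=\sqrt{P_0}$ is irrational on almost all Riccati fibres. In particular, $\mu_0$ is irrational outside a countable subset of $H_0$.

\medskip\noindent\textbf{Step 3.} Consider a point of $H_0$ at which the series converges and $\mu_0$ is irrational. For $\tilde y=x^{-1/2}y$ the equation is $(w\partial_w)^2\tilde y=P\tilde y$. At $s=0$ its solutions are $w^{\pm\mu_0}$, so the monodromy around $|w|=1$ has distinct eigenvalues. Hence $w^{\mu_0}$ extends to an eigensolution that is holomorphic in $(\lambda,s)$. The corresponding function $u=\mu_0+\sum_{m\geq1}u_ms^m$ is single-valued near $|w|=1$, and \eqref{riccati2} gives
\[
(w\partial_w+2\mu_0)u_m=P_m-\textstyle\sum_{0<i<m}u_iu_{m-i}.
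\]
By induction, $u_m$ is a Laurent polynomial in $w$ whose coefficients are algebraic functions on $H_0$. Let $\mu_m$ be its constant term. The eigenvalue is $e^{2\pi i\mu}$, where $\mu=\sum_{m\geq0}\mu_ms^m$. The circle $|w|=1$ separates $\{0,t\}$ from $\{1,\infty\}$, so $x_1=\pm2\cos2\pi\mu$.

Along a Riccati fibre, \eqref{riccati} confines $\mu$ to a countable set, so $\mu$ is constant there. Each algebraic function $\mu_m$ with $m\geq1$ therefore has infinitely many zeros, and vanishes identically. We conclude that, on every fibre outside a countable set, and near each of its points over $t=0$, the trace $x_1$ is a constant $\pm2\cos2\pi\mu_0$ with $\mu_0$ irrational. Replacing $x$ by $1-x$ gives the same statement for $x_2$ at the points over $t=1$.

\medskip\noindent\textbf{Step 4.} Take an irreducible fibre for which both statements hold and at which no real root vanishes. From a general point of it, lift the standard paths from $t$ to $0$ and to $1$. Analytic continuation along them shows that $x_1$ and $x_2$ are constant near that point. By the equation $\Phi=0$, so is $x_3$.

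The fibre is a finite cover of the $t$-line. So the point $(x_1,x_2,x_3)$ is periodic under both transformations in (P3). The first is affine in $(x_2,x_3)$, and its linear part has determinant $1$ and trace $x_1^2-2$. Its eigenvalues $e^{\pm4\pi i\mu_0}$ are not roots of unity. Its only periodic point is therefore the solution of $\partial\Phi/\partial x_2=\partial\Phi/\partial x_3=0$. The second transformation similarly gives $\partial\Phi/\partial x_1=0$. Thus $(x_1,x_2,x_3)$ is a singular point of the surface $\Phi=0$, contradicting (P3).
\end{proof}

\end{document}
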